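\documentclass[notitlepage,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\ddim}{\operatorname{ddim}}
\newcommand{\dind}{\operatorname{dind}}
\newcommand{\sgrad}{\operatorname{sgrad}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bq}{/\!\!/}

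\begin{document}

\title{Non-commutative Integrability, Analytic Integrals\\ and Bi-quotients of Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bolsinov and Jovanovi\'c proved that non-commutative integrability implies Liouville
integrability by $C^\infty$ integrals, applied this to bi-quotients of compact Lie
groups, and conjectured that analytic systems have analytic commuting integrals.
We disprove the conjecture and find the exact boundary: the implication holds in a
Denjoy--Carleman class if and only if the class is not quasianalytic. On every
bi-quotient we thus obtain commuting integrals in each Gevrey class of order greater
than one. For a large family of bi-quotients we construct complete commuting sets of
polynomial integrals. The family contains all quotients by tori, all $k$--symmetric
spaces with connected isotropy group and, with one exception in $E_8$, all simply
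connected compact homogeneous spaces of positive Euler characteristic.
\end{abstract}

{\small
\centerline{{\bf Key words:} Mishchenko--Fomenko conjecture, quasianalytic classes,}
\centerline{geodesic flows, bi-quotients, polynomial integrals}
}

\section{Introduction}

This paper asks how regular the commuting integrals of a non-commutatively integrable
system can be made, both in general and for geodesic flows on bi-quotients.

We work with a Hamiltonian system
\begin{equation}\label{ham}
\dot x=\sgrad h(x)
\end{equation}
on a connected symplectic manifold $(M,\omega)$ of dimension $2n$. Let $\mathcal F$ be
an algebra of its integrals, closed under the Poisson bracket. At a general point the
differentials of its elements span a space of dimension $\ddim\mathcal F$, on which the
Poisson tensor has a kernel of dimension $\dind\mathcal F$. One calls $\mathcal F$
{\it complete}, and the system {\it non-commutatively integrable}, when
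$\ddim\mathcal F+\dind\mathcal F=2n$.

\begin{definition}{\rm
The system (\ref{ham}) is {\it Liouville integrable in a class} $\mathcal C$ of
functions if $\mathcal C$ contains $n$ commuting integrals which are independent on an
open dense set.}
\end{definition}

Mishchenko and Fomenko, who introduced non-commutative integrability \cite{MF},
conjectured that it implies Liouville integrability in the class to which $\mathcal F$
belongs. For finite-dimensional Lie algebras of integrals this is a theorem of Sadetov
\cite{Sa}. Bolsinov and Jovanovi\'c settled the $C^\infty$ case \cite[Theorem 1.2]{BJ}
and stated the general real-analytic case as \cite[Conjecture 1.1]{BJ}; see also
\cite{BJs,JSV}. Analytic systems which are integrable smoothly but not analytically are
known \cite{BT,Bu}, but they do not come with a complete algebra of analytic integrals.

The main application in \cite{BJ} is to the geodesic flow on a bi-quotient of a compact
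Lie group, with the metric induced by a bi-invariant one. This flow has a complete
algebra of integrals polynomial in momenta, and so it is Liouville integrable in
$C^\infty$ \cite[Theorem 5.1]{BJ}. Commuting {\it polynomial} integrals have been found
for particular families. Apart from symmetric spaces, these include Stiefel manifolds,
adjoint orbits and some of their suborbits, and various quotients of classical groups
\cite{Th,BJ2,MP,DGJ,My,LP}, as well as the bi-quotients treated by Paternain and
Spatzier \cite{PS} and Bazaikin \cite{Ba}.

Our results are the following.

\begin{itemize}
\item Under the hypotheses of \cite[Theorem 1.2]{BJ}, or in the presence of a proper
integral, an analytic non-commutatively integrable system is Liouville integrable in
every non-quasianalytic Denjoy--Carleman class. The integrals are independent on an
open set of full measure. This applies to all bi-quotients (section 2).

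\item Conjecture 1.1 of \cite{BJ} is false, and it remains false if the integrals are
allowed to lie in any quasianalytic Denjoy--Carleman class. There are counterexamples
on the torus $T^{2n}$, with no singular fibres, for every $n\ge3$, and this range of $n$
is optimal. Another counterexample is a charged particle in a constant magnetic field
on a flat $5$--torus (sections 3 and 4).

\item The geodesic flow on a bi-quotient $\fG\bq\fU$ with connected $\fU$ is Liouville
integrable by polynomial integrals whenever $\fu$ is reached from $\fg\oplus\fg$ by a
chain of symmetric subalgebras, followed by passage to the fixed points of a finite
cyclic or dihedral group (section 5). This covers all $k$--symmetric spaces with
connected isotropy group and, with one exception in $E_8$, all $\fU$ normalized by a
maximal torus (section 6).
\end{itemize}

We do not decide whether {\it every} bi-quotient has a complete commuting set of
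polynomial integrals. The counterexamples show that a positive answer cannot come from
the general conjecture.

Lie groups are written $\fG,\fH,\fU$ and their Lie algebras $\fg,\mathfrak h,\fu$. We put
$T^k=\R^k/\Z^k$, write $\ann V$ for the annihilator of a subspace $V$, and $\ord_xf$ for
the order of vanishing of $f$ at $x$.

\section{Integrals in non-quasianalytic classes}

Let $m=(m_k)$ be a sequence with $1=m_0\le m_1$, such that $m_{k+1}/m_k$ is
nondecreasing and $(m_{k+1}/m_k)^{1/k}$ is bounded. A smooth function on an analytic
manifold belongs to the {\it Denjoy--Carleman class} $\mathcal C_m$ if on each compact
subset of a chart
\begin{equation}\label{dc}
|\partial^\beta f|\le C\,R^{|\beta|}\,|\beta|!\,m_{|\beta|}\qquad\mbox{for all }\beta,
\end{equation}
with some constants $C,R$. This class is an algebra containing the analytic functions,
and it is closed under composition and differentiation \cite{BM}. It is
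{\it quasianalytic} if a function of the class on a connected manifold is determined by
its Taylor series at one point. By the Denjoy--Carleman theorem this happens exactly
when $\sum m_k/((k+1)m_{k+1})=\infty$. The analytic class is given by $m_k=1$. The Gevrey
classes $m_k=(k!)^{s-1}$, $s>1$, are not quasianalytic.

\begin{theorem}\label{pos}
Let $M,\omega,h$ be analytic and let $\mathcal F$ be a complete algebra of analytic
integrals, $l=\ddim\mathcal F$. Assume one of the following:

(a) $M$ is compact, or $\mathcal F$ contains a proper function;

(b) $\mathcal F$ contains generically independent functions $f_1,\dots,f_l$ with
$\{f_i,f_j\}=a_{ij}(f_1,\dots,f_l)$.

Then every non-quasianalytic class $\mathcal C_m$ contains $n$ commuting integrals which
are independent on an open set of full measure.
\end{theorem}

{\it Proof.} We refine the construction with Darboux balls of \cite{BJ}, which goes back
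to Brailov. Put $r=\dind\mathcal F$ and $2q=l-r$, so that $n=q+r$. In case (a) choose
generically independent $f_1,\dots,f_l\in\mathcal F$ so that $\phi=(f_1,\dots,f_l)$ is
proper. In both cases, by analyticity, the points where $d\phi$ has rank $l$ and
$(\{f_i,f_j\})$ has rank $2q$ form an open set $U_0$ of full measure.

In case (b) let $U=U_0$, $P=\phi(U_0)$ and $\pi=\phi|_U$. In case (a) the regular values
of $\phi$ form an open set of full measure, by Sard's theorem. Its preimage $U$ has full
measure too. Let $P$ be the space of connected components of the fibres of $\phi|_U$.
By Ehresmann's theorem $P$ is an analytic manifold and the projection $\pi:U\to P$ is a
proper submersion. On $U$ the differential of $\{f_i,f_j\}\in\mathcal F$ is a combination
of the $df_k$, so this function descends to $P$. We delete from $P$, and accordingly
from $U$, the closed null set where the matrix of these brackets has rank less than $2q$.

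In either case $P$ is now an analytic Poisson manifold of dimension $l$ and constant
rank $2q$, and $\pi$ is a Poisson submersion. A smooth function $F$ with compact support
in $P$ lifts to a smooth integral $\tilde F$ on $M$. In case (a) we extend $F\circ\pi$ by
zero; in case (b) we extend $F$ by zero to $\R^l$ and compose with $\phi$. Commuting
functions have commuting lifts, and disjoint supports stay disjoint.

Say that a function is of {\it Beurling type} if (\ref{dc}) holds for every $R>0$, with
$C$ depending on $R$. We use two standard facts about a non-quasianalytic sequence.
First, there are nonzero functions $u\ge0$ of Beurling type on $\R$ with compact support
(this follows from \cite[Theorem 1.3.5]{Ho}). Second, Beurling type is preserved under
multiplication by analytic functions and under composition with analytic maps
(Fa\`a di Bruno's formula and $m_k^{1/k}\to\infty$). Translate $u$ so that the right end
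of its support is $1$, and set $\chi(t)=\int_t^\infty(\tau-t)u(\tau)\,d\tau$. Then $\chi$
is of Beurling type, $\chi=0$ for $t\ge1$, and $\chi>0$, $\chi'<0$ for $t<1$.

By Vitali's covering theorem, $P$ is, up to a null set, a disjoint union of countably
many closed balls $B_\alpha=\{\sum G_i^2\le\delta_\alpha\}$ in analytic Darboux
coordinates $G_1,\dots,G_l$. Here $G_i$ is conjugate to $G_{q+i}$ for $i\le q$, and the
last $r$ coordinates are Casimirs. Let $h_1,\dots,h_n$ be the commuting functions
$G_i^2+G_{q+i}^2$ ($i\le q$) and $G_j^2$ ($j>2q$). Put $\rho=\sum h_i/\delta_\alpha$ and
$$
F_1^\alpha=\chi(\rho),\qquad F_i^\alpha=\chi(\rho)h_i,\quad i=2,\dots,n.
$$
These functions commute and are supported in $B_\alpha$. Their differentials have exterior
product $\delta_\alpha^{-1}\chi'\chi^{n-1}dh_1\wedge\dots\wedge dh_n$, which is nonzero
almost everywhere in $B_\alpha$.

Cover $M$ by the interiors of compact coordinate balls $K_1,K_2,\dots$ and let
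$\|f\|_j=\sup_{K_j,\,\beta}|\partial^\beta f|/(|\beta|!\,m_{|\beta|})$. The lifts
$\tilde F_i^\alpha$ are of Beurling type, so all their norms are finite. Choose
$\varepsilon_\alpha>0$ with $\varepsilon_\alpha\|\tilde F_i^\alpha\|_j\le2^{-\alpha}$ for
$j\le\alpha$. The series $g_i=\sum_\alpha\varepsilon_\alpha\tilde F_i^\alpha$ converge in
every norm. Hence $g_1,\dots,g_n$ are commuting integrals of class $\mathcal C_m$. They are
independent almost everywhere in each $\pi^{-1}(B_\alpha)$. q.e.d.

\medskip

Let $\fG$ be a compact connected Lie group. Let $\fU\subset\fG\times\fG$ be a closed
subgroup whose action $g\mapsto g_1gg_2^{-1}$ on $\fG$ is free. We write $\fG\bq\fU$ for
the quotient, and $ds_0^2$ for the metric induced on it by a bi-invariant metric.

\begin{corollary}\label{allbi}
On every bi-quotient $\fG\bq\fU$ the geodesic flow of $ds_0^2$ is Liouville integrable
in every non-quasianalytic class $\mathcal C_m$, with integrals independent almost
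everywhere.
\end{corollary}

Indeed, up to a constant factor in the metric,
$\fG\bq\fU=\fU\backslash(\fG\times\fG)/\Delta\fG$. By \cite[Theorem 5.1]{BJ} the flow has
a complete algebra of analytic integrals, and this algebra contains the proper
function $h$.

\section{Commuting functions on the three-torus}

In this section $\mathcal C_m$ is a quasianalytic class, and $A$ is a linear function on
$\R^3$ with rationally independent coefficients. Thus $A$ is injective on $\Z^3$, and each
plane $A=\mathrm{const}$ has dense image in $T^3$. Functions on $T^3$ are regarded as
periodic functions on $\R^3$. The next theorem says that the constant Poisson structure
on $T^3$ with these planes as leaves has no integrable system of class $\mathcal C_m$.

\begin{theorem}\label{torus}
If $f,g\in\mathcal C_m(T^3)$ and $df\wedge dg\wedge dA\equiv0$, then $df\wedge dg\equiv0$.
\end{theorem}

We shall use resolution of singularities in the following form, due to Hironaka in the
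analytic case and to Bierstone and Milman in general \cite[Theorem 5.9]{BM}. Let
$\psi\not\equiv0$ be of class $\mathcal C_m$ on $\R^k$. Every point has a neighbourhood $W$
and a finite composition $\sigma:W'\to W$ of blowings-up with smooth centres such that,
in suitable local coordinates of class $\mathcal C_m$, the function $\psi\circ\sigma$ is a
monomial times a nonvanishing function. The map $\sigma$ is proper and surjective, and its
fibres are connected. If a product of functions of the class has this monomial form, so
does each factor.

The first lemma is a weak form of a fact familiar from Novikov's problem on plane
sections of periodic surfaces \cite{Dy}.

\begin{lemma}\label{open}
Every continuous function $f$ on $T^3$ is constant on some unbounded connected subset of
some plane $A=\mathrm{const}$.
\end{lemma}

{\it Proof.} Suppose that all components of all fibres of $F=(f,A):\R^3\to\R^2$ are
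compact. Then each point $x$ has a bounded open neighbourhood $V_x$ whose boundary misses
the fibre through $x$. Hence $|F-F(x)|\ge2\varepsilon_x>0$ on $\partial V_x$. Put
$V_x'=V_x\cap\{|F-F(x)|<\varepsilon_x\}$. A connected set which meets $V'_x$, and whose
image under $F$ has diameter less than $\varepsilon_x$, misses $\partial V_x$ and so lies
in $V_x$. Finitely many $V_x'$ cover the unit cube, and an integer translation changes $F$
by a constant. So there are $\varepsilon,R>0$ such that every connected set whose image
has diameter less than $\varepsilon$ has itself diameter less than $R$.

Take an open cover of $\R^2$ of multiplicity at most $3$ by sets of diameter less than
$\varepsilon$. Pull it back to a cube of side $R$, pass to connected components and
extract a finite subcover. This cover has multiplicity at most $3$, and none of its sets
meets two opposite faces. This contradicts Lebesgue's covering theorem. q.e.d.

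\begin{lemma}\label{ratio}
Let $f,\psi\in\mathcal C_m(\R^2)$ be nonzero and $df\wedge d\psi\equiv0$. Then
$\ord_x\psi/\ord_xf$ is locally constant on the zero set of $f$.
\end{lemma}

{\it Proof.} Let $f(x)=0$ and resolve $f\psi$ near $x$. In coordinates $y$ centred at a
zero $x'$ of $f\circ\sigma$ we have $f\circ\sigma=uy^a$ and $\psi\circ\sigma=vy^b$, where
$a\ne0$ and $u,v$ do not vanish. Multiply the Jacobian of these two functions by
$y_1y_2/(uvy^{a+b})$ and let $y\to0$. The result is $a_1b_2-a_2b_1=0$. So $b=\nu a$ with
$\nu\ge0$, and near $x'$
$$
|\psi\circ\sigma|\asymp|f\circ\sigma|^\nu,
$$
where $\asymp$ means equality up to a factor bounded away from $0$ and $\infty$. This
relation determines $\nu$. Hence $\nu$ is locally constant on the zero set of
$f\circ\sigma$, and so constant on the connected set $\sigma^{-1}(x)$. Since $\sigma$ is
proper and surjective, $|\psi|\asymp|f|^\nu$ near $x$. Therefore $\ord\psi=\nu\ord f$ at
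all zeros of $f$ near $x$. q.e.d.

\medskip

For a function $\psi$ on $\R^3$, let $\ord'_x\psi$ be the order at $x$ of its restriction
to the plane $A=A(x)$.

\begin{lemma}\label{trans}
Let $\psi\in\mathcal C_m(\R^3)$, let $N$ be a positive integer and
$E=\{x:\ord'_x\psi\ge N\}$. If $A$ takes infinitely many values on a bounded subset of
$E$, then $\ord_x\psi\ge N$ at some point $x$.
\end{lemma}

{\it Proof.} In linear coordinates $(y_1,y_2,A)$ the set $E$ is the zero set of
$\Theta=\sum_{|\beta|<N}(\partial_y^\beta\psi)^2$. We may assume $\Theta\not\equiv0$. Take
a convergent sequence in $E$ on which $A$ is injective, resolve $\Theta$ near its limit,
and lift the sequence. The lifts accumulate at some point, near which the zero set of
$\Theta\circ\sigma$ is a union of coordinate planes. Two of the lifts lie in the same
plane and can be joined inside it by a segment. The image of this segment is a smooth
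path in $E$ along which $A$ is not constant. Part of the path is a smooth graph
$y=\gamma(A)$. Taylor's formula in $y$ gives $\psi=O(|y-\gamma(A)|^N)$, so $\psi$ has order
at least $N$ at the points of this graph. q.e.d.

\medskip

{\it Proof of theorem \ref{torus}.} As in transcendence theory, we compare a zero
estimate with an auxiliary polynomial. Suppose that some minor
$J=\partial_if\,\partial_jg-\partial_jf\,\partial_ig$ is not identically zero. Its order is
finite at every point, upper semicontinuous and periodic. So it is bounded by a
constant $b$.

We claim that for each nonzero polynomial $P(u,v)$ of degree at most $D$,
\begin{equation}\label{zero}
\ord_xP(f,g)\le(b+1)D\qquad\mbox{for all }x\in\R^3.
\end{equation}
This is clear for constants. Otherwise we may assume $P_u\ne0$. With $\psi=P(f,g)$ we have
$$
J\cdot P_u(f,g)=\partial_i\psi\,\partial_jg-\partial_j\psi\,\partial_ig .
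$$
Thus $\ord_x\psi-1\le b+\ord_xP_u(f,g)$, and (\ref{zero}) follows by induction on $D$.

By lemma \ref{open} we may assume, after subtracting a constant, that $f$ vanishes on an
unbounded connected subset $K$ of a plane $\Pi=\{A=a\}$. Fix $x_0\in K$. Since $\Pi$ is
dense in $T^3$, no nonzero function $P(f,g)$ vanishes identically on $\Pi$. By
quasianalyticity all its orders $\ord'$ on $\Pi$ are finite. In particular
$e=\ord'_{x_0}f$ is a positive integer.

By (\ref{zero}), the space $V=\{P(f,g):\deg P\le D\}$ has dimension $N+1$, where
$N=D(D+3)/2$. By hypothesis any two elements of $V$ have zero Jacobian on $\Pi$. If they
have the same order $\ord'_{x_0}$, their leading terms are binary forms of equal degree
with zero Jacobian, and hence proportional. So each step of the filtration of $V$ by
$\ord'_{x_0}$ has codimension at most one. Consequently there is a nonzero $\psi\in V$
with $\ord'_{x_0}\psi\ge N$.

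Lemma \ref{ratio}, applied on $\Pi$, gives $\ord'_x\psi\ge N/e$ for all $x\in K$. By
periodicity the same holds on $K+\Z^3$. As $K$ is unbounded, $K-k$ meets the unit cube for
infinitely many $k\in\Z^3$, and the values $a-A(k)$ taken by $A$ on these sets are
distinct. By lemma \ref{trans}, $\ord_x\psi\ge N/e$ at some point $x$. Now (\ref{zero}) gives
$$
D(D+3)\le 2e(b+1)D,
$$
which is false for large $D$. q.e.d.

\section{Counterexamples to the analytic conjecture}

Put
$$
A=\sqrt2\,y_1+\sqrt3\,y_2+y_3,\qquad \tau=\varphi_0-\sqrt2\,\varphi_1 .
$$
For $n\ge3$ consider the torus $T^{2n}$ with angular coordinates $y=(y_1,y_2,y_3)$,
$s=(s_1,\dots,s_{n-2})$ and $\varphi=(\varphi_0,\dots,\varphi_{n-2})$, and let
\begin{equation}\label{ex}
\omega=dy_1\wedge dy_2+dA\wedge d\tau+\sum_{j=1}^{n-2}ds_j\wedge d\varphi_j,
\qquad h=\sum_{j=1}^{n-2}\cos2\pi s_j .
\end{equation}

\begin{theorem}\label{counter}
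The system (\ref{ex}) has an algebra of analytic integrals which is complete at every
point of $T^{2n}$, and whose level sets are isotropic $(n-1)$--tori. However, the
differentials of any commuting family of integrals of a quasianalytic class
$\mathcal C_m$ span a space of dimension at most $n-1$ at every point.
\end{theorem}

{\it Proof.} The functions $y_1,y_2,A,\tau,s_j,\varphi_j$ ($j\ge1$) are Darboux coordinates
on the universal cover. The flow fixes $y$ and $s$, and up to a common sign
$$
\dot\varphi_j=2\pi\sin2\pi s_j\quad(j\ge1),\qquad\dot\varphi_0=\sqrt2\,\dot\varphi_1 .
$$
These frequencies are rationally independent for a dense set of $s$. Hence the smooth
integrals are exactly the smooth functions of $(y,s)$. For two such functions
\begin{equation}\label{br}
\{f,g\}\,dy_1\wedge dy_2\wedge dA=\pm\,d_yf\wedge d_yg\wedge dA .
\end{equation}
So the trigonometric polynomials in $(y,s)$ form an algebra $\mathcal F$ of integrals
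with $\ddim\mathcal F=n+1$ and $\dind\mathcal F=n-1$ at every point.

Let $g_1,g_2,\dots$ be commuting integrals of class $\mathcal C_m$. Fix $s$. By (\ref{br})
and theorem \ref{torus}, $d_yg_i\wedge d_yg_j=0$ for all $i,j$. So the $d_yg_i$ span at
most a line, and the $dg_i$ span a space of dimension at most $1+(n-2)$. q.e.d.

\begin{remark}{\rm
The bound $n\ge3$ is optimal for nonconstant Hamiltonians. For $n=1$ the function $h$
suffices. For $n=2$ a complete analytic algebra contains a function generically
independent of $h$, and this function commutes with $h$.}
\end{remark}

The same obstruction occurs in a simple mechanical system. Take $T^5$ with angular
coordinates $(y,\varphi_0,\varphi_1)$, and use on its universal cover the linear
coordinates $x=(y_1,y_2,A,\tau,\varphi_1)$. With $p$ denoting the conjugate momenta, let
\begin{equation}\label{mag}
\begin{gathered}
\omega=\sum_{i=1}^5dp_i\wedge dx_i+dx_1\wedge dx_2+dx_3\wedge dx_4,\\
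h=\tfrac12\bigl(J_1+\sqrt2\,J_2+p_5^2\bigr),\qquad J_1=p_1^2+p_2^2,\quad J_2=p_3^2+p_4^2 .
\end{gathered}
\end{equation}
This system on $T^*T^5$ describes a charged particle on a flat torus in a constant
magnetic field.

\begin{theorem}\label{magnetic}
The system (\ref{mag}) has a complete algebra of analytic integrals satisfying both (a)
and (b) of theorem \ref{pos}. It is not Liouville integrable in any quasianalytic class
$\mathcal C_m$.
\end{theorem}

{\it Proof.} Introduce the guiding centre $X=x+(p_2,-p_1,p_4,-p_3,0)\in T^5$, and let
$Y\in T^3$ be its $y$--component. Then
$$
\omega=dX_1\wedge dX_2+dX_3\wedge dX_4+dp_5\wedge dX_5+dp_2\wedge dp_1+dp_4\wedge dp_3 .
$$
The flow fixes $Y,J_1,J_2,p_5$. It rotates the planes $(p_1,p_2)$ and $(p_3,p_4)$, and it
translates the angles $\varphi_1,\varphi_0$ of $X$. Up to signs, the four frequencies are
$1/2\pi$, $\sqrt2/2\pi$, $p_5$ and $\sqrt2\,p_5$. They are rationally independent when
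$2\pi p_5\notin\mathbb Q(\sqrt2)$. So every smooth integral depends only on
$Y,J_1,J_2,p_5$, and the bracket of two integrals is given by (\ref{br}) with $Y$ in place
of $y$.

The analytic functions of these variables form an algebra $\mathcal F\ni h$ with
$\ddim\mathcal F=6$ and $\dind\mathcal F=4$. Thus $\mathcal F$ is complete and (a) holds.
For (b) take the six functions $\rho_j\cos2\pi Y_j$, $\rho_j\sin2\pi Y_j$, where
$(\rho_1,\rho_2,\rho_3)=(1+J_1,1+J_2,e^{p_5})$. They determine $Y,J_1,J_2,p_5$
analytically. Finally, by theorem \ref{torus}, the differentials of commuting integrals of
class $\mathcal C_m$ span a space of dimension at most $1+3<5$. q.e.d.

\medskip

Together with theorem \ref{pos}, this answers the question of regularity.

\begin{corollary}
Let $\mathcal C_m$ be a Denjoy--Carleman class. All analytic non-commutatively integrable
systems satisfying (a) are Liouville integrable in $\mathcal C_m$ if and only if
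$\mathcal C_m$ is not quasianalytic. The same holds with (b) in place of (a). In particular,
Conjecture 1.1 of \cite{BJ} is false.
\end{corollary}

\begin{remark}{\rm
In both examples one of the local Casimirs of $\mathcal F$, namely $A$, is multi-valued.
The definitions of \cite{BJ} allow this. We do not know whether the conjecture holds when
the centre of $\mathcal F$ is required to contain $\dind\mathcal F$ independent functions.}
\end{remark}

\section{Polynomial integrals on bi-quotients}

If a finite group $\Gamma$ acts by automorphisms on a Lie algebra $\fl$, we write
$\fl^\Gamma$ for the subalgebra of fixed points. For $|\Gamma|=2$ this subalgebra is called
{\it symmetric}. The action may be nontrivial on the centre of $\fl$, and it need not come
from an action on a compact group.

\begin{definition}{\rm
A subalgebra $\fu$ of a compact Lie algebra $\fl$ is {\it accessible} if there is a chain
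\begin{equation}\label{chain}
\fl=\fl_0\supset\fl_1\supset\dots\supset\fl_s\supset\fl_{s+1}=\fu,\qquad
\fl_{i+1}=\fl_i^{\Gamma_i},
\end{equation}
in which $|\Gamma_i|=2$ for $i<s$, and $\Gamma_s$ is a finite cyclic or dihedral group.}
\end{definition}

\begin{theorem}\label{poly}
Let $Q=\fG\bq\fU$ be a bi-quotient such that $\fU$ is connected and $\fu$ is accessible in
$\fg\oplus\fg$. Then the geodesic flow of $ds_0^2$ is Liouville integrable by means of
analytic integrals which are polynomial in momenta.
\end{theorem}

The functions we use are of a known kind. Chains of subalgebras were used by Thimm
\cite{Th}. For a symmetric pair our functions are those of Mikityuk \cite{Mi}, who proved
completeness on the whole Lie algebra (see also \cite{JSV}). Closely related algebras for
automorphisms of finite order are studied over $\C$ by Panyushev and Yakimova \cite{PY},
and they occur in cyclotomic Gaudin models \cite{VY}. Two further things are needed here.
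The integrals must be real, and they must remain complete on the zero level of the moment
map, which may consist entirely of singular elements. For the second point we adapt the
argument by which Ginzburg \cite{Gi} proved that the global nilpotent cone is isotropic, a
property first found by Laumon \cite{La}.

\subsection*{The integrals}

Let a finite cyclic or dihedral group $\Gamma$ act on a compact Lie algebra $\fl$, and so
on $\fl^*$. Realize $\Gamma$ as a subgroup of $PGL_2(\R)$, choosing $z\mapsto\pm z$ if
$|\Gamma|=2$. Fix $z_0\in\R$ whose orbit is free and does not contain $\infty$. For
$x\in\fl^*$ put
$$
L(x,z)=\sum_{\gamma\in\Gamma}\frac{\gamma x}{z-\gamma z_0},\qquad
\bar x=\sum_{\gamma\in\Gamma}\gamma x .
$$
Note that $\bar x=0$ exactly when $x\in\ann\fl^\Gamma$. Let $\mathcal A(\fl,\Gamma)$ be the
real algebra generated by the polynomials $x\mapsto p(L(x,z))$. Here $p$ is a homogeneous
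$\ad^*$--invariant polynomial of positive degree, and $z\in\R\setminus\Gamma z_0$. For fixed
$p$ these polynomials span a finite-dimensional space, which contains $p$ (let $z\to z_0$).
Thus $\mathcal A(\fl,\Gamma)$ is finitely generated and contains the invariants. Its
elements are invariant under $\fl^\Gamma$, so they commute with all polynomials pulled back
from $(\fl^\Gamma)^*$.

\begin{lemma}\label{comm}
The Lie--Poisson bracket of two elements of $\mathcal A(\fl,\Gamma)$ vanishes on
$\ann\fl^\Gamma$. If $|\Gamma|=2$, it vanishes identically.
\end{lemma}

{\it Proof.} Let $f=p(L(x,z))$ and $g=q(L(x,w))$. By continuity we may assume that the
orbits of $z_0,z,w$ are free and distinct and do not contain $\infty$. Fix $x$, and let
$P\in\fl$ be the differential of $p$ at $L(x,z)$. Put
$$
\xi(t)=\sum_{\gamma}\frac{\gamma^{-1}P}{z-\gamma t},
$$
and define $\eta(t)$ in the same way from $q$ and $w$. Then $\xi(z_0)=df(x)$ and
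$\xi(\gamma t)=\gamma\xi(t)$, and likewise for $\eta$.

The form $\Lambda=L(x,t)\,dt$ on $\mathbb P^1$ has simple poles, with residue $\gamma x$ at
$\gamma z_0$ and $-\bar x$ at $\infty$. In the cases considered, either $\bar x=0$ or
$\Gamma$ fixes $\infty$. Comparing residues, we get $\gamma^*\Lambda=\gamma\Lambda$. So the
scalar form $\langle\Lambda,[\xi,\eta]\rangle$ is $\Gamma$--invariant.

Its residue at $z_0$ is $\{f,g\}(x)$. Its residue at $z$ is
$-\langle L(x,z),[P,\eta(z)]\rangle$, which is zero because $p$ is invariant. The same holds
at $w$. There is no pole at $\infty$: either $\bar x=0$, or $\Gamma$ fixes $\infty$ and then
$\xi(\infty)=0$. The residue theorem gives $|\Gamma|\,\{f,g\}(x)=0$. q.e.d.

\subsection*{Curves of nilpotent elements}

In this subsection $\fl$ is complex reductive. An element $x\in\fl^*$ is {\it nilpotent} if
all homogeneous invariants of positive degree vanish at $x$. Equivalently, $x\in\ann\fb$ for
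some Borel subalgebra $\fb$. The space $\ann\fb$ is the cotangent space at $\fb$ to the flag
variety $\mathcal B$.

Let $x(t)$ be a holomorphic curve of nilpotent elements. The parameter runs over a disc,
which we replace by a smaller disc whenever necessary. As there are finitely many nilpotent
orbits, we may write $x(t)=\Ad^*_{g(t)}x_0$. So there is a holomorphic curve $\fb(t)$ in
$\mathcal B$ with $x(t)\in\ann\fb(t)$. Define
$$
\theta(x)=\langle x,\dot\fb\rangle .
$$
This function of $t$ does not depend on the choice of $\fb(t)$. Indeed, there are finitely
many orbits in $\mathcal B\times\mathcal B$, so for two choices we may assume that
$(\fb,\fb')$ stays in one orbit. Both velocities are then generated by the same
$\zeta(t)\in\fl$, and both pairings equal $\langle x,\zeta\rangle$.

Clearly $\theta$ is invariant under automorphisms and additive over direct sums of Lie
algebras, and $\theta(cx)=c\,\theta(x)$ for constants $c$. Replacing $\fb$ by $g\fb$, we get
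\begin{equation}\label{gauge}
\theta(\Ad^*_{g}x)=\theta(x)+\langle x,g^{-1}\dot g\rangle
\end{equation}
for any curve $g(t)$ in the group.

Suppose now that $x(t)$ is fixed by a finite group $\Gamma$ of automorphisms, and that its
restriction $y(t)$ to $\fl^\Gamma$ is also nilpotent. Then
\begin{equation}\label{restr}
\theta(x)=\theta(y),
\end{equation}
where the right side is computed in $\fl^\Gamma$. To see this, write
$y(t)=\Ad^*_{g(t)}y_0$ with $g(t)$ in the connected subgroup with Lie algebra $\fl^\Gamma$.
Restriction $(\fl^*)^\Gamma\to(\fl^\Gamma)^*$ is an equivariant isomorphism, so
$x(t)=\Ad^*_{g(t)}x_0$ with $x_0$ restricting to $y_0$. Now apply (\ref{gauge}) to both curves.

\begin{lemma}\label{res}
Let $x_1,\dots,x_N$ be regular maps from a smooth algebraic curve $C$ to $\fl^*$, and let
$z_1,\dots,z_N\in\C$ be distinct. Suppose that $L(t,z)=\sum x_i(t)/(z-z_i)$ is nilpotent for
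all $t$ and $z$. Then the $x_i$ and their sum are nilpotent, and at a general point of $C$
$$
\sum\theta(x_i)=\theta\Bigl(\sum x_i\Bigr).
$$
\end{lemma}

{\it Proof.} Using an invariant form, regard $L$ as a nilpotent element of $[\fl,\fl]$ over
the field of rational functions on $C\times\mathbb P^1$. Fix $\fb_0\in\mathcal B$. Since
$\mathcal B$ is projective, the morphism $u\mapsto\exp(u\ad L)\fb_0$ from the affine line
extends to $u=\infty$. Its value $\fb$ there is defined over the same field and is fixed by
all $\exp(u\ad L)$. Hence $L\in\fb$ and, being nilpotent, $L\in[\fb,\fb]\cong\ann\fb$.

The rational map $\fb:C\times\mathbb P^1\to\mathcal B$ is regular outside a finite set. After
deleting finitely many points of $C$, it is regular everywhere. By continuity
$x_i\in\ann\fb(t,z_i)$ and $\sum x_i\in\ann\fb(t,\infty)$. For fixed $t$ the form
$\langle L,\partial_t\fb\rangle\,dz$ is holomorphic on $\mathbb P^1$ apart from simple poles.
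Its residue is $\theta(x_i)$ at $z_i$ and $-\theta(\sum x_i)$ at $\infty$, and the residues
add up to zero. q.e.d.

\subsection*{Completeness}

{\it Proof of theorem \ref{poly}.} Take a chain (\ref{chain}) in $\fl=\fg\oplus\fg$. Let
$\mathcal A$ be generated by the pull-backs of the algebras $\mathcal A(\fl_i,\Gamma_i)$ under
the restriction maps $\fl^*\to\fl_i^*$, which are Poisson. All elements of $\mathcal A$ are
$\fU$--invariant. Functions from different steps of the chain commute. By lemma \ref{comm},
the bracket of any two elements of $\mathcal A$ vanishes on $\ann\fu$.

Identify $T^*\fG$ with $\fG\times\fg^*$ by left translations. The Liouville form and the
moment map of the action of $\fG\times\fG$ are
$$
\lambda=\langle x,g^{-1}dg\rangle,\qquad\Phi(g,x)=(\Ad^*_gx,-x).
$$
Put $Z=\Phi^{-1}(\ann\fu)$, so that $T^*Q=Z/\fU$. The functions $f\circ\Phi$,
$f\in\mathcal A$, descend to commuting analytic functions on $T^*Q$ which are polynomial in
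momenta. The Hamiltonian is among them, since it comes from an invariant quadratic form on
$\fl^*$. It remains to show that $\dim Q$ of them are independent.

Complexify all objects. Let $\mathcal N\subset Z_\C$ be the common zero set of the generators
of $\mathcal A$, composed with $\Phi$. Consider an algebraic curve $(g(t),x(t))$ in
$\mathcal N$, and let $\mu_i(t)$ be the restriction of $\Phi(g(t),x(t))$ to $\fl_i$. By the
definition of $\mathcal N$, the element $L(\mu_i,z)$ is nilpotent for all $z$ and all $i\le s$,
and $\mu_{s+1}=0$. In particular every $\mu_i$ is nilpotent. Lemma \ref{res} and (\ref{restr})
give
$$
|\Gamma_i|\,\theta(\mu_i)=\sum_{\gamma\in\Gamma_i}\theta(\gamma\mu_i)=\theta(\bar\mu_i)
=|\Gamma_i|\,\theta(\mu_{i+1}).
$$
Hence $\theta(\mu_0)=\theta(\mu_{s+1})=0$. On the other hand, by (\ref{gauge}),
$$
\theta(\mu_0)=\theta(\Ad^*_gx)-\theta(x)=\langle x,g^{-1}\dot g\rangle .
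$$
So $\lambda$ vanishes on every algebraic curve in $\mathcal N$, and therefore on the smooth part
of $\mathcal N$. The same is then true of $d\lambda$. Thus $\mathcal N$ is isotropic and
\begin{equation}\label{dimN}
\dim\mathcal N\le\dim\fG .
\end{equation}

The points of $\fG_\C$ at which $\fu_\C$ acts locally freely form a Zariski open set containing
$\fG$. The part $Z_\C^0$ of $Z_\C$ over this set is a vector bundle. So it is smooth and
irreducible, of dimension $2\dim\fG-\dim\fU$. A finite set of our generators defines a regular
map on $Z_\C^0$. Its fibre over $0$ contains the zero section, so it is not empty, and it
satisfies (\ref{dimN}). By the theorem on the dimension of fibres, the generic rank of this map
is at least $\dim\fG-\dim\fU=\dim Q$. The connected manifold $Z$ is a real form of $Z_\C^0$, so
the map has the same generic rank on $Z$, and hence on $T^*Q$. q.e.d.

\begin{remark}{\rm
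Any function in $\mathcal A$ can serve as the Hamiltonian. So the same integrals work for every
metric on $Q$ given by a positive definite quadratic form belonging to $\mathcal A$.}
\end{remark}

\section{Homogeneous spaces and other examples}

A homogeneous space $\fG/\fH$ is the bi-quotient with $\fU=\{e\}\times\fH$. Every nonzero
compact Lie algebra has a nontrivial involution. So we can go down from $\fg\oplus\fg$ to
$0\oplus\fg$ through symmetric subalgebras, and theorem \ref{poly} gives:

\begin{corollary}\label{ksym}
Let $\fH$ be connected, with $\mathfrak h$ accessible in $\fg$. Then the geodesic flow of
$ds^2_0$ on $\fG/\fH$ is Liouville integrable by polynomial integrals. This applies when
$\mathfrak h$ is the fixed algebra of any finite cyclic or dihedral group of automorphisms, in
particular to $k$--symmetric spaces for every $k$.
\end{corollary}

\begin{corollary}\label{reg}
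Let $\fG\bq\fU$ be a bi-quotient with $\fU$ connected and normalized by a maximal torus of
$\fG\times\fG$. Suppose that $\fu$ does not meet a simple ideal of $\fg\oplus\fg$ of type $E_8$ in
a subalgebra of type $4A_2$. Then the geodesic flow of $ds_0^2$ is Liouville integrable by
polynomial integrals.
\end{corollary}

{\it Proof.} Let $\ft$ be a Cartan subalgebra normalizing $\fu$. Among the subalgebras which
contain $\fu+\ft$ and can be reached from $\fg\oplus\fg$ through symmetric subalgebras, choose a
minimal one, $\fl'$. Let $R'\supset R$ be the root systems of $\fl'$ and $\fu+\ft$. A nontrivial
character $\Z R'/\Z R\to\{\pm1\}$ would define a nontrivial involution of $\fl'$ fixing $\fu+\ft$,
contrary to minimality. So $\Z R'/\Z R$ is finite of odd order.

It follows that $\fu$ is the sum of a subspace of the centre of $\fl'$ and of semisimple
subalgebras of maximal rank in the simple ideals of $\fl'$, whose root lattices have odd index.
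By the classification of Borel and de Siebenthal \cite{BS}, the proper subalgebras of this kind are
\begin{gather*}
A_2\subset G_2,\qquad 2A_2\subset F_4,\qquad 3A_2\subset E_6,\qquad A_2+A_5\subset E_7,\\
A_8,\quad A_2+E_6,\quad 2A_4,\quad 4A_2\ \subset E_8 .
\end{gather*}
The last case is excluded, since an ideal of $\fl'$ of type $E_8$ is an ideal of $\fg\oplus\fg$.
Each of the others is the fixed algebra of an automorphism of order $3$ or $5$. A subspace of the
centre is the fixed space of a linear involution. Hence $\fu$ is the fixed algebra of one
automorphism of $\fl'$ of order dividing $30$, and so it is accessible. q.e.d.

\medskip

Corollary \ref{reg} covers all bi-quotients by tori. It also covers all spaces $\fG/\fH$ with
$\fH$ connected and of maximal rank, provided that there is no factor of type $E_8/4A_2$. These are
the simply connected compact homogeneous spaces of positive Euler characteristic without such a
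factor. As far as we know, these statements and corollary \ref{ksym} are new in this generality.

Theorem \ref{poly} also recovers the Gromoll--Meyer sphere, treated in \cite{PS}. There $\fu$ is
the diagonal in three of the four summands of
$4\,\mathfrak{sp}(1)\subset\mathfrak{sp}(2)\oplus\mathfrak{sp}(2)$, and it is reached by symmetric
steps.

\begin{remark}{\rm
Our argument misses $E_8/4A_2$ because the chain $E_8\supset A_2+E_6\supset4A_2$ has two steps of
order $3$. An element of order $3$ in $PGL_2(\R)$ has no real fixed point, so lemma \ref{comm}
applies to it only at the last step. For this space, and for bi-quotients with non-accessible $\fu$
in general, we prove only corollary \ref{allbi}.}
\end{remark}

\end{document}
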